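\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cB{\mathcal B}
\newcommand\fg{\mathfrak g}
\newcommand\fn{\mathfrak n}
\newcommand\ft{\mathfrak t}
\newcommand\fa{\mathfrak a}
\newcommand\ba{\mathbf a}
\newcommand\bs{\mathbf s}
\newcommand\bp{\mathbf p}
\newcommand\ep{\varepsilon}
\newcommand\tz{\tilde z}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\begin{document}
\title{Curves with Many Points over $\F_2$ from the Group $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ihara's constant $A(q)$ measures how many rational points a curve of large genus over $\F_q$ can have.
Using class field towers, Duursma and Mak \cite{DM13} showed that $A(2)\geq 0.3169\ldots$.
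We prove that $A(2)\geq 4/11=0.3636\ldots$.
The curves form an explicit Galois tower of Artin--Schreier extensions, which is built from a rational curve of root elements in the Chevalley group of type $E_7$.
\end{abstract}

\section{Introduction}
\label{introduction}
The asymptotic study of rational points on curves over a fixed finite field goes back to Ihara \cite{Ihara81}, who observed that the Hasse--Weil bound is far from sharp when the genus is large.
For a function field $F$ with full constant field $\F_q$, let $g(F)$ be its genus and $N(F)$ the number of its rational places.
Ihara's constant is
$$A(q)=\limsup_{g(F)\to\infty}\frac{N(F)}{g(F)}.$$
Drinfeld and Vl\u{a}du\c{t} \cite{DV83} proved that $A(q)\le \sqrt q-1$.
If $q$ is a square, then modular curves give equality (see \cite{Ihara81} and \cite{TVZ82}), and so does the explicit tower of Garcia and Stichtenoth \cite{GS95}.
No other value of $A(q)$ is known.
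For $q$ neither a square nor a prime, strong lower bounds were found by Zink \cite{Zink85} and by Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS15}.

These constructions give nothing over prime fields.
Serre \cite{Serre20} used class field towers to prove that $A(q)>0$ for all $q$, and the case $q=2$ has since been the main test for this method.
We take the following list from Beelen's survey \cite[\S2.1]{Beelen22}.
$$\begin{array}{ll}
A(2)\geq 0.2222\ldots & \text{Serre \cite{Serre20}, Schoof \cite{Schoof92}},\\
A(2)\geq 0.2555\ldots & \text{Niederreiter--Xing \cite{NX98}},\\
A(2)\geq 0.2579\ldots & \text{Xing--Yeo \cite{XY07}},\\
A(2)\geq 0.3023\ldots & \text{Kuhnt \cite{Kuhnt02}},\\
A(2)\geq 0.3169\ldots & \text{Duursma--Mak \cite{DM13}}.
\end{array}$$
These towers are shown to be infinite by inequalities of Golod--Shafarevich type, which do not provide equations.
Bassa and Ritzenthaler \cite{BR20} found explicit towers with positive limit over prime fields, but their construction excludes $\F_2$ and $\F_3$.

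In this paper, we improve the bound for $A(2)$ without class field theory.
Let $\fg$ be the Lie algebra of the simply connected Chevalley group of type $E_7$ over $\F_2$, realized by $56\times 56$ matrices.
The branch vertex of the affine Dynkin diagram defines a $\Z/4\Z$-grading of $\fg$.
The piece of degree one is a tensor product of spaces of dimensions $4$, $4$ and $2$.
Let $E(z)\in\fg[z]$ be the matrix corresponding to
$$(1,z,z^2,z^3)\otimes(1,z,z^2,z^3)\otimes(1,z)$$
(see \S\ref{roots} and \S\ref{definition} for details).
For a matrix $X$, let $\sigma(X)$ be the matrix obtained by squaring every entry.
Our result is the following.

\begin{theo}[See Proposition \ref{infinite} and Theorem \ref{genus theorem}]
\label{main thm}
Let $F_0=\F_2(z)$ and $X_0=1$.
For $n\geq 1$, choose a $56\times56$ matrix $X_n$ over an algebraic closure of $F_0$ such that
$$\sigma(X_n)+X_n=\frac{z^2+z}{(z^5+z^4+1)^2}\,X_{n-1}E(z),$$
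and let $F_n$ be the field generated over $F_{n-1}$ by its entries.
Then $F_n/F_0$ is Galois, the full constant field of $F_n$ is $\F_2$, and $[F_n:F_0]\to\infty$.
Moreover,
$$N(F_n)\geq 3\,[F_n:F_0]\quad\text{and}\quad g(F_n)-1\le \frac{33}{4}\,[F_n:F_0].$$
In particular,
$$A(2)\geq \frac{4}{11}.$$
\end{theo}

The theorem closes almost half of the gap between the bound of Duursma and Mak and the upper bound $\sqrt2-1=0.4142\ldots$.
It does not determine $A(2)$, whose value remains open.

The three rational places of $F_0$ split for an obvious reason, and only the two places dividing $z^5+z^4+1=(z^2+z+1)(z^3+z+1)$ can ramify.
The work lies in bounding the wild ramification at these two places.
We rewrite the equations in terms of products with one factor for each simple affine root.
The bound then reduces to a few inequalities in the affine root system.
Two coincidences make the constant small.
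The degree of $E(z)$ is odd, which allows the denominator above to be a square, and the two long arms of the diagram are equal, which causes cancellation in characteristic $2$.

Several ingredients have well-known antecedents.
The fields $F_n$ come from pulling back Lang's isogeny \cite{Lang56}.
Torsion fields of Drinfeld modules are of the same kind.
They underlie the towers in \cite{GS95} and \cite{BBGS15} (cf.\ \cite{Elkies01}), and their ramification is known to be bounded (cf.\ \cite{Mornev24}).
Products with one factor for each simple root appear in Lusztig's description of the Deligne--Lusztig varieties of Coxeter elements \cite{Lusztig76}.
Measuring ramification by the radius of a disc over which a covering splits is the point of view of Abbes--Saito \cite{AS02} and Xiao \cite{Xiao10}, and weighted sums similar to those in \S\ref{chains} occur in Abrashkin's description of ramification groups \cite{Abrashkin95}.
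We do not use any theorem from these papers.
The proof needs only standard facts on function fields \cite{Stichtenoth09}, Chevalley groups \cite{Steinberg16} and affine root systems \cite{Kac90}.

Here is the plan.
In \S\ref{preliminaries} we prove a criterion for bounded ramification and collect what we need about $E_7$.
In \S\ref{tower} we define the tower, show that it is infinite, and reduce the genus bound to a local estimate.
We prove this estimate for the place of degree $3$ in \S\ref{cubic} and for the place of degree $2$ in \S\ref{quadratic}.

\section{Preliminaries}
\label{preliminaries}
\subsection{Notation}
\label{notation}
Let $C$ be an algebraic closure of $F_0=\F_2(z)$, and let $t,\ep,Z$ be indeterminates.
For a commutative $\F_2$-algebra $R$, let $\sigma$ be the endomorphism of $R[[t]]$ which squares the coefficients and fixes $t$.
It acts on matrices entry by entry.
We write $e(P'|P)$ for a ramification index and $d(P'|P)$ for a different exponent.

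Suppose that we are given a finite place $P$ of $F_0$, an extension $v$ to $C$ of its normalized valuation, and a real number $B>1$.
We then extend $v$ to $K=C(\ep,t)$ by
$$v\Big(\sum c_{ij}\ep^it^j\Big)=\min_{i,j}\,(v(c_{ij})+iB),$$
and we denote by $\cO$ the valuation ring of $K$.
The valuation of a vector or a matrix is the minimum of the valuations of its coordinates in a basis defined over $\F_2$.
We put $\tz=z+\ep$.

\subsection{Lang's Equation}
\label{Lang}
Let $H$ be a square matrix over $F_0$ with $H^2=0$, and set $M=M(z)=1+tH(z)$.
Then $M^{-1}=M$.
Choose $X=\sum_{n\geq0}X_nt^n$ with entries in $C[[t]]$ such that $X_0=1$ and
\begin{equation}
\label{Lang eq}
\sigma(X)=XM,\quad\text{that is,}\quad \sigma(X_n)+X_n=X_{n-1}H\quad (n\geq1).
\end{equation}
Let $F_n$ be the field generated over $F_0$ by the entries of $X_1,\ldots,X_n$.
Iterating \eqref{Lang eq} gives
\begin{equation}
\label{iterate}
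\sigma^k(X)=XN_k(z),\quad\text{where}\quad N_k(z)=M(z)M(z^2)\cdots M(z^{2^{k-1}}).
\end{equation}

\begin{lemm}
\label{basic}
The fields $F_n$ have the following properties.
\begin{enumerate}[(i)]
\item The extension $F_n/F_0$ is finite and Galois.
\item A place of $F_0$ at which $H$ is regular is unramified in $F_n$. It splits completely if $H$ vanishes there.
\item If $H$ is regular at $\zeta\in\F_{2^k}$ and $N_k(\zeta)$ has infinite order, then $[F_n:F_0]\to\infty$.
\end{enumerate}
\end{lemm}
\begin{proof}
Each entry of $X_n$ satisfies an Artin--Schreier equation over $F_{n-1}$.
Two solutions of \eqref{Lang eq} differ by left multiplication by a matrix over $\F_2[[t]]$.
This proves (i).

Suppose that $H$ is regular at a place.
By induction on $n$, the right-hand sides of the Artin--Schreier equations, and hence their solutions, are regular above this place.
If $H$ vanishes there, then so do the right-hand sides.
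This proves (ii).

For (iii), suppose that $\bigcup_nF_n$ is finite over $F_0$.
Reducing $X$ at a place over $z=\zeta$, we get an invertible matrix $\bar X$ over $\F_{2^{ke}}[[t]]$ for some $e\geq1$.
By \eqref{iterate}, $\bar X=\sigma^{ke}(\bar X)=\bar XN_k(\zeta)^e$.
So $N_k(\zeta)$ has finite order.
\end{proof}

The next proposition bounds the different at all levels of the tower at once.

\begin{prop}
\label{different}
Let $P$ be a finite place of $F_0$ and let $B>1$.
Set $z_j=z^{1/2^j}\in C$ and $\Pi_k=M(z_k)\cdots M(z_2)M(z_1)$, with $\Pi_0=1$.
Assume that for every $v$ over $P$ as in \S\ref{notation} and every $k\geq0$, the matrix
$$\Delta_k=\Pi_k\,M(z)M(\tz)\,\Pi_k^{-1}$$
has entries in $\cO$.
Then $d(P'|P)\le B\,e(P'|P)$ for every $n$ and every place $P'$ of $F_n$ over $P$.
\end{prop}
\begin{proof}
Choose $v$ over $P'$.
For $\varphi=\sum c_i\ep^i\in C[[\ep]]$, put $w(\varphi)=\inf_i(v(c_i)+iB)$.
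Then $w(\varphi\psi)\geq w(\varphi)+w(\psi)$ and $w(\varphi^2)=2w(\varphi)$.
The series with $w>-\infty$ form a ring $\cB$.
If $p\in\F_2[z]$ is irreducible, then $v(p(z))\le1<B$.
So $p(\tz)=p(z)(1+u)$ with $u\in C[\ep]$ and $v(u)>0$.
It follows that a fraction whose numerator lies in $C[\ep]$ and whose denominator is a product of such elements $p(\tz)$ belongs to $\cB$ and satisfies $w\geq v$.
In particular, the coefficients of the powers of $t$ in $\Delta_k$ have entries with $w\geq0$.

The field $F_\infty=\bigcup_n F_n$ is separable over $F_0$.
By Hensel's lemma, there is a unique homomorphism $T\colon F_\infty\to C[[\ep]]$ such that $T(z)=\tz$ and $T(y)\equiv y\bmod\ep$.
The coefficient of $\ep$ in $T(y)$ is $dy/dz$.
We claim that $T(F_\infty)\subseteq\cB$.

Set $W_k=N_k(z)N_k(\tz)^{-1}$.
Since $\sigma^k(\Pi_k)=N_k(z)$, we have
$$W_0=1,\qquad W_{k+1}=\sigma^k(\Delta_k)W_k.$$
So the coefficients of the powers of $t$ in $W_k$ also have entries with $w\geq0$.
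We have $\sigma^k(T(X))\equiv\sigma^k(X)\bmod\ep^{2^k}$, and hence \eqref{iterate} gives
$$T(X)\equiv XW_k\mod \ep^{2^k}.$$
As $k$ is arbitrary, the entries of $T(X_n)$ satisfy $w\geq\min_{i\le n}v(X_i)$.
The entries of the matrices $X_n$ generate $F_\infty$ as an $F_0$-algebra, and $T(F_0)\subseteq\cB$.
The claim follows.

Let $\cO_P\subset F_0$ be the local ring of $P$.
By weak approximation, there is a uniformizer $y\in F_n$ at $P'$ which is integral over $\cO_P$.
The $\cO_P$-module $\cO_P[y]$ is finitely generated, and $w\geq0$ on $T(\cO_P)$.
Thus $w$ is bounded below on $T(\cO_P[y])$.
Applying this to $y^{2^k}$ for all $k$, we get $w(T(y))\geq0$.
In particular $v(dy/dz)\geq-B$.
Since $P$ is a finite place, $d(P'|P)/e(P'|P)=v(dz/dy)\le B$.
\end{proof}

\subsection{The Affine Root System}
\label{roots}
Let $Q$ be the free abelian group on the vertices of the affine Dynkin diagram of type $E_7$:
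$$\begin{array}{ccccccccccccc}
&&&&&&\eta&&&&&&\\
&&&&&&|&&&&&&\\
\alpha_3&-&\alpha_2&-&\alpha_1&-&\xi&-&\beta_1&-&\beta_2&-&\beta_3.
\end{array}$$
We call the vertices the simple roots.
The Cartan matrix defines a positive semidefinite form $(\ ,\ )$ on $Q$, whose radical is generated by
$$\delta=4\xi+2\eta+3(\alpha_1+\beta_1)+2(\alpha_2+\beta_2)+(\alpha_3+\beta_3).$$
The quotient $\bar Q=Q/\Z\delta$ is the root lattice of type $E_7$.
We write $\bar\gamma$ for the image of $\gamma\in Q$.

The real roots are the elements $\gamma\in Q$ with $(\gamma,\gamma)=2$, and the imaginary roots are the non-zero multiples of $\delta$.
The non-zero coefficients of a root all have the same sign.
For two roots, we have $|(\gamma,\gamma')|\le2$, and $(\gamma,\gamma')=\pm2$ implies $\gamma\in\pm\gamma'+\Z\delta$.
Let $\deg\gamma$ denote the coefficient of $\xi$ in $\gamma$.

Let $G$ be the simply connected Chevalley group of type $E_7$ over $\F_2$, with root subgroups $x_{\bar\gamma}$.
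Its Lie algebra $\fg$ is spanned by $\ft=\bar Q\otimes\F_2$ and the root vectors $e_{\bar\gamma}$.
We regard $G$ as a subgroup of $\GL_{56}$ through the minuscule representation.
The matrix $e_{\bar\gamma}$ sends the basis vector of weight $\lambda$ to the one of weight $\lambda+\bar\gamma$ if there is one, and to zero otherwise.
We have $e_{\bar\gamma}^2=0$ and $x_{\bar\gamma}(u)=1+ue_{\bar\gamma}$.
The adjoint action is written as $g\cdot Y$.

For a real root $\gamma$, set
$$e_\gamma=t^{\deg\gamma}e_{\bar\gamma},\qquad x_\gamma(u)=x_{\bar\gamma}(t^{\deg\gamma}u),\qquad \fg_\gamma=\F_2e_\gamma.$$
We also set $\fg_{n\delta}=t^{4n}\ft$ and
$$\fn=\bigoplus_{\deg\gamma\geq1}\fg_\gamma\subset t\fg[t].$$
We keep these symbols after extending scalars, and write $Y(\gamma)$ for the component of $Y\in\fn$ in $\fg_\gamma$.
No signs occur in characteristic $2$.
For a simple root $\alpha$, a real root $\gamma$ and $\lambda\in\ft$, we have
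\begin{equation}
\label{action}
\begin{aligned}
x_\alpha(u)\cdot e_\gamma&=
\begin{cases}
e_\gamma & ((\gamma,\alpha)\geq0)\\
e_\gamma+ue_{\gamma+\alpha} & ((\gamma,\alpha)=-1)\\
e_\gamma+ut^{\deg(\gamma+\alpha)}\bar\alpha+u^2e_{\gamma+2\alpha} & ((\gamma,\alpha)=-2),
\end{cases}\\
x_\alpha(u)\cdot t^{4n}\lambda&=t^{4n}\lambda+u(\bar\alpha,\lambda)e_{n\delta+\alpha}.
\end{aligned}
\end{equation}
Let $\iota$ be the symmetry of the diagram which exchanges $\alpha_i$ and $\beta_i$.
It acts linearly on $\fn$ by $e_\gamma\mapsto e_{\iota\gamma}$ and $t^{4n}\lambda\mapsto t^{4n}\iota\lambda$.
By \eqref{action}, it commutes with the actions of $x_\xi(u)$, $x_\eta(u)$ and
$$y_i(u)=x_{\alpha_i}(u)x_{\beta_i}(u)\quad (i=1,2,3).$$

The roots of degree one are
$$\gamma(i,i',l)=\xi+(\alpha_1+\cdots+\alpha_i)+(\beta_1+\cdots+\beta_{i'})+l\eta\quad(0\le i,i'\le3,\ 0\le l\le1).$$
The pairing of two of them is one less than the number of positions in which the two triples agree.
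We identify the degree one part $\fn_1$ of $\fn$ with $\F_2^4\otimes\F_2^4\otimes\F_2^2$, by matching $e_{\gamma(i,i',l)}$ with the standard basis vector of index $(i,i',l)$.
Vectors are columns, and their entries are indexed from $0$.

The three arms of the diagram give a homomorphism $\SL_4\times\SL_4\times\SL_2\to G$.
We normalize it so that $x_{\alpha_i}(u)$ is the image of the elementary matrix in the first factor with entry $u$ at $(i,i-1)$, and similarly for $\beta_i$ and $\eta$.
Let $U\subset G$ be the image of the triples of lower unitriangular matrices.
By \eqref{action}, $U$ acts on $\fn_1$ as the tensor product of the standard representations.

The following lemma lets us test the hypothesis of Proposition \ref{different} in the Lie algebra.

\begin{lemm}
\label{integral}
Let $K$ and $\cO$ be as in \S\ref{notation}.
Let $\gamma,\gamma'$ be real roots with $(\gamma,\gamma')\in\{0,1\}$, let $u,u'\in K$ and let $g\in G(K)$.
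If $v(g\cdot(ue_\gamma+u'e_{\gamma'}))\geq0$, then $gx_\gamma(u)x_{\gamma'}(u')g^{-1}\in G(\cO)$.
\end{lemm}
\begin{proof}
Fix a Borel subgroup $G_+$ containing the standard maximal torus.
Let $\Sigma$ be the set of the $27$ roots in the abelian unipotent radical of the parabolic subgroup of type $E_6$ containing $G_+$.
It consists of the highest root, $16$ roots having pairing $1$ with it, and $10$ roots orthogonal to it.
The Weyl group of type $E_7$ is transitive on ordered pairs of roots with pairing $0$, and on those with pairing $1$.
After changing $g$, we may therefore assume that $\bar\gamma,\bar\gamma'\in\Sigma$.

Let $\fa$ be the $K$-span of the $e_\rho$ with $\rho\in\Sigma$.
For $Y=\sum u_\rho e_\rho\in\fa$, put $\exp Y=\prod x_\rho(u_\rho)$.
By Chevalley's commutator formula, $\exp$ is $G_+(K)$-equivariant.
The variety $G/G_+$ is projective, and $G\to G/G_+$ has sections Zariski-locally.
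Hence we can write $g=g_1g_2$ with $g_1\in G(\cO)$ and $g_2\in G_+(K)$.
Let $Y=ue_\gamma+u'e_{\gamma'}$.
Then $g_2\cdot Y\in\fa$ has coordinates in $\cO$, and so
$$g(\exp Y)g^{-1}=g_1\exp(g_2\cdot Y)g_1^{-1}\in G(\cO).\qedhere$$
\end{proof}

\subsection{Newton Bases}
\label{Newton}
Set $\ba(Z)=(1,Z,Z^2,Z^3)$ and $\bs(Z)=(1,Z)$.
Let $z_1,z_2,\ldots$ be any sequence in $C$.
For $1\le i\le 3$ and $j\geq1$, set
$$u_{ij}=\begin{cases}z_{j-i}+z_j&(j>i)\\0&(j\le i).\end{cases}$$
We also set $\bp(Z)=(p_0(Z),\ldots,p_3(Z))$, where $p_0=1$ and $p_i(Z)=(Z+z_1)\cdots(Z+z_i)$.

\begin{lemm}
\label{frames}
There exist $b_0,b_1,\ldots\in U(\F_2[z_1,z_2,\ldots])$ with the following properties.
\begin{enumerate}[(i)]
\item For $j\geq1$, we have $b_j\cdot e_\xi=\ba(z_j)\otimes\ba(z_j)\otimes\bs(z_j)$.
\item For $j\geq1$, we have $b_j^{-1}b_{j-1}=x_\eta(u_{1j})y_1(u_{1j})y_2(u_{2j})y_3(u_{3j})$.
\item The three factors of $b_0^{-1}$ send $\ba(Z)$, $\ba(Z)$ and $\bs(Z)$ to $\bp(Z)$, $\bp(Z)$ and $(1,Z+z_1)$ respectively.
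\end{enumerate}
\end{lemm}
\begin{proof}
For $0\le i\le3$, put $p_i^{(j)}=p_i$ if $j\le i$, and $p_i^{(j)}=(Z+z_{j-i+1})\cdots(Z+z_j)$ if $j\geq i$.
This polynomial is monic of degree $i$.
So there is a unique lower unitriangular matrix $n_j$ with
$$\ba(Z)=n_j\,(p_0^{(j)},\ldots,p_3^{(j)}).$$
Let $b_j$ be the image of $(n_j,n_j,n_j')$, where $n_j'$ is the upper left $2\times2$ block of $n_j$.
Then (iii) holds by definition, and (i) follows by putting $Z=z_j$.
Finally, we have
$$p_i^{(j)}=p_i^{(j-1)}+u_{ij}\,p_{i-1}^{(j-1)}\quad(1\le i\le3).$$
Thus $n_j^{-1}n_{j-1}$ is bidiagonal, with subdiagonal entries $u_{1j},u_{2j},u_{3j}$.
It is the product of the three elementary matrices in this order, which gives (ii).
\end{proof}

\section{The Tower}
\label{tower}
\subsection{Definition}
\label{definition}
We define $E(z)\in\fg[z]$ by $tE(z)=\ba(z)\otimes\ba(z)\otimes\bs(z)\in\fn_1$.
Set
$$f(z)=(z^2+z+1)(z^3+z+1),\qquad h(z)=\frac{z^2+z}{f(z)^2},\qquad M(z)=1+th(z)E(z).$$
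Let $\tau(z)$ be the lower unitriangular matrix with $\tau(z)\ba(Z)=\ba(Z+z)$.
Let $g_0(z)\in U$ be the image of $(\tau(z),\tau(z),1)$, and put $g(z)=g_0(z)x_\eta(z)$.
Then $g(z+\ep)=g(z)g(\ep)$ and $g(z)\cdot e_\xi=tE(z)$.
Hence $E(z)^2=0$ and
\begin{equation}
\label{conjugate}
M(z)=g(z)x_\xi(h(z))g(z)^{-1}.
\end{equation}
In the rest of the paper, $F_n$ denotes the field attached to $H=hE$ in \S\ref{Lang}.
It is the field in Theorem \ref{main thm}.

Let $z_1,z_2,\ldots\in C$ with $f(z_j)\neq0$, and set $\Pi_k=M(z_k)\cdots M(z_1)$.
By Lemma \ref{frames}, $M(z_j)=b_jx_\xi(h(z_j))b_j^{-1}$, and so
\begin{equation}
\label{Coxeter}
\begin{gathered}
\Pi_k=b_k\,c_k\cdots c_2c_1\,b_0^{-1},\\
c_j=x_\xi(h(z_j))\,x_\eta(u_{1j})\,y_1(u_{1j})\,y_2(u_{2j})\,y_3(u_{3j}).
\end{gathered}
\end{equation}
Note that $c_j$ has exactly one factor for each simple root.
For roots of positive degree, we write $\gamma\xrightarrow{j}\gamma'$ if the component $\fg_\gamma\to\fg_{\gamma'}$ of the action of $c_j$ is non-zero.

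\begin{lemm}
\label{step}
Suppose that $\gamma\xrightarrow{j}\gamma'$.
\begin{enumerate}[(i)]
\item We have $\gamma'-\gamma=\sum_\alpha n_\alpha\alpha$ with $n_\alpha\geq0$. The component $\fg_\gamma\to\fg_{\gamma'}$ is a linear map defined over $\F_2$, multiplied by
$$h(z_j)^{n_\xi}\,u_{1j}^{n_\eta}\prod_{i=1}^3u_{ij}^{n_{\alpha_i}+n_{\beta_i}}.$$
\item Either $\deg\gamma'\le\deg\gamma+1$, or there is an integer $n$ such that $\deg\gamma=4n-1$ and $\gamma'=n\delta+\xi$.
\end{enumerate}
\end{lemm}
\begin{proof}
Both assertions follow from \eqref{action}.
For (ii), note that the factor $x_\xi$ acts last and is the only one which changes the degree.
It raises the degree by $2$ only on $e_{n\delta-\xi}$.
\end{proof}

\subsection{The Limit of the Tower}
\begin{prop}
\label{infinite}
We have $[F_n:F_0]\to\infty$.
\end{prop}
\begin{proof}
Let $z_0,z_1,z_2,z_3\in C$ be distinct, and assume that none of them is a zero or a pole of $h$.
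We claim that $\Pi_3\cdot tE(z_0)$ has degree $5$ in $t$, and that its leading term is a non-zero multiple of $t^5E(z_3)$.

Consider a sequence $\gamma_0\xrightarrow{1}\gamma_1\xrightarrow{2}\gamma_2\xrightarrow{3}\gamma_3$ with $\deg\gamma_0=1$ and $\deg\gamma_3\geq5$.
By Lemma \ref{step}, the degrees are $1,2,3,5$, and $\gamma_3=\delta+\xi$.
The first step can add only $\xi$.
The second can also add $\eta,\alpha_1,\beta_1$, and the third can also add $\alpha_2,\beta_2$.
In degrees $1,2,3$, a simple root other than $\xi$ is added at most once in each step.
Comparing coefficients with $\delta$, we see that $\gamma_0=\gamma(3,3,l)$ and that every available $\alpha_i$ and $\beta_i$ is added.
The first step requires $(\gamma_0,\xi)=-1$, so $l=1$.
Then $(\gamma_1,\eta)=0$, so $\eta$ is added in the third step only.
Thus the successive additions to $\gamma_0$ must be
$$\xi;\qquad \alpha_1,\ \beta_1,\ \xi;\qquad \alpha_2,\ \beta_2,\ \alpha_1,\ \beta_1,\ \eta,\ 2\xi.$$
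At each addition but the last, the current root has pairing $-1$ with the simple root being added.
Before the last, the current root is $\delta-\xi$.
So by Lemma \ref{frames} (iii), the part of $c_3c_2c_1b_0^{-1}\cdot tE(z_0)$ of degree at least $5$ is
$$p_3(z_0)^2(z_0+z_1)\,h(z_1)\,u_{12}^2\,h(z_2)\,u_{23}^2\,u_{13}^3\,h(z_3)^2\;e_{\delta+\xi}\neq0.$$
Since $b_3\cdot e_{\delta+\xi}=t^5E(z_3)$, the claim follows.

Now take $\zeta\in\F_{16}\setminus\F_4$ and put $z_j=\zeta^{1/2^j}$ for $j\geq0$.
The claim applies to any four consecutive terms of this sequence.
By Lemma \ref{step} (ii), three consecutive factors $M(z_j)$ send an element of $\fn$ of degree at most $4n$ to one of degree at most $4n+3$.
By induction, the leading term of $\Pi_{3n}\cdot tE(\zeta)$ is therefore a non-zero multiple of $t^{4n+1}E(z_{3n})$.
We have $\Pi_{4n}=N_4(\zeta)^n$, so $N_4(\zeta)$ has infinite order.
We conclude by Lemma \ref{basic} (iii).
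\end{proof}

Let $P_2$ and $P_3$ be the places of $F_0$ defined by $z^2+z+1$ and $z^3+z+1$.
Set
$$B_2=\frac{13}{4},\qquad B_3=4.$$

\begin{theo}
\label{genus theorem}
Let $r\in\{2,3\}$.
For every place $P'$ of $F_n$ over $P_r$, we have
$$d(P'|P_r)\le B_r\,e(P'|P_r).$$
Moreover, the full constant field of $F_n$ is $\F_2$, and
$$N(F_n)\geq3\,[F_n:F_0],\qquad g(F_n)-1\le\frac{33}{4}\,[F_n:F_0].$$
\end{theo}
\begin{proof}
The bound for the different follows from Lemma \ref{reduction}, Proposition \ref{cubic prop} and Proposition \ref{quadratic prop} below.
Here we deduce the other assertions.

The polynomial $E(z)$ has degree $7$, while $h$ vanishes at $0$ and $1$ and has a zero of order $8$ at $\infty$.
So $H=hE$ is regular outside $P_2$ and $P_3$, and it vanishes at the three rational places.
By Lemma \ref{basic} (ii), these three places split completely.
Hence the full constant field is $\F_2$, and $N(F_n)\geq3[F_n:F_0]$.
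By the same lemma and the Hurwitz genus formula,
$$\frac{2g(F_n)-2}{[F_n:F_0]}\le-2+2B_2+3B_3=\frac{33}{2}.\qedhere$$
\end{proof}

By Proposition \ref{infinite}, $N(F_n)\to\infty$, and hence $g(F_n)\to\infty$ by the Hasse--Weil bound.
Therefore $A(2)\geq 3/(33/4)=4/11$.
Together with Lemma \ref{basic} (i), this gives Theorem \ref{main thm}.

\subsection{Reduction to the Lie Algebra}
\label{Lie}
From here on, fix $r\in\{2,3\}$ and put $B=B_r$.
Let $v$ be any valuation over $P_r$ as in \S\ref{notation}, and set $z_j=z^{1/2^j}$ for $j\geq0$.
We can write $z=\zeta+\pi$, where $\zeta\in\F_{2^r}$ and $v(\pi)=1$.
Thus
\begin{equation}
\label{valuations}
v(z_j)\geq0,\qquad v(h(z_j))=-2\cdot2^{-j},\qquad v(z_{j-r}+z_j)=2^{-j}\quad(j\geq r).
\end{equation}
In particular $b_j$ and $g(z_j)$ lie in $G(\cO)$.
A prime on a polynomial in $Z$ denotes the derivative with respect to $Z$.
We define two elements of $\fn_1\otimes C(\ep)$ by
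\begin{align*}
Y^{\mathrm I}&=\ba(\tz)\otimes\ba(\tz)\otimes\big(h(\tz)\bs(\tz)+h(z)\bs(z)\big),\\
Y^{\mathrm{II}}&=\ep h(z)\big(\ba'(z)\otimes\ba(z)+\ba(z)\otimes\ba'(z)\big)\otimes\bs(z).
\end{align*}

\begin{lemm}
\label{reduction}
Assume that $v(\Pi_k\cdot Y^{\mathrm I})\geq0$ and $v(\Pi_k\cdot Y^{\mathrm{II}})\geq0$ for all $k\geq0$ and all $v$ over $P_r$.
Then $d(P'|P_r)\le B\,e(P'|P_r)$ for every place $P'$ of $F_n$ over $P_r$.
\end{lemm}
\begin{proof}
Write $h=h(z)$ and $\tilde h=h(\tz)$.
By \eqref{conjugate}, we have $M(\tz)M(z)=g(z)R_1R_2\,g(z)^{-1}$, where
\begin{align*}
R_1&=g_0(\ep)\,x_\eta(\ep)x_\xi(\tilde h)x_\eta(\ep)^{-1}\,x_\xi(h)\,g_0(\ep)^{-1},\\
R_2&=g_0(\ep)\,x_\xi(h)\,g_0(\ep)^{-1}\,x_\xi(h).
\end{align*}
The root subgroups of the $\gamma(i,i',0)$ commute with each other.
By the commutator formula, $g_0(\ep)$ acts on their product as it acts on the span of the $e_{\gamma(i,i',0)}$.
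So
\begin{align*}
R_1&=g_0(\ep)\,x_\xi(h+\tilde h)x_{\xi+\eta}(\ep\tilde h)\,g_0(\ep)^{-1},\\
R_2&=x_{\xi+\alpha_1}(\ep h)x_{\xi+\beta_1}(\ep h)\prod_{i+i'\geq2}x_{\gamma(i,i',0)}(\ep^{i+i'}h).
\end{align*}
We conjugate by $\Pi_kg(z)$ and apply Lemma \ref{integral} to $R_1$, to the product of the first two factors of $R_2$, and to each remaining factor (with $u'=0$).
The corresponding elements of the Lie algebra are
$$\Pi_k\cdot Y^{\mathrm I},\qquad \Pi_k\cdot Y^{\mathrm{II}},\qquad \ep^{i+i'}h\,\Pi_kg(z)\cdot e_{\gamma(i,i',0)}\quad(i+i'\geq2).$$
The first two are integral by assumption.
By \eqref{action}, \eqref{conjugate} and \eqref{valuations}, the action of $M(z_j)$ lowers valuations by at most $4\cdot2^{-j}$.
So the remaining elements have valuation at least $2B-2-4>0$.
Hence $\Pi_kM(\tz)M(z)\Pi_k^{-1}\in G(\cO)$.
Its inverse is the matrix $\Delta_k$ in Proposition \ref{different}, which gives the assertion.
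\end{proof}

\subsection{Chains of Roots}
\label{chains}
Let $Y$ be $Y^{\mathrm I}$ or $Y^{\mathrm{II}}$, and fix $k\geq0$.
Set $Y_j=c_j\cdots c_1b_0^{-1}\cdot Y$.
By \eqref{Coxeter}, $v(\Pi_k\cdot Y)=v(Y_k)$.

Choose a root $\gamma_k$ with $v(Y_k(\gamma_k))=v(Y_k)$.
For $j=k,k-1,\ldots,1$, choose $\gamma_{j-1}$ so that the contribution of $Y_{j-1}(\gamma_{j-1})$ to $Y_j(\gamma_j)$ has the least valuation among all contributions.
Then $Y_j(\gamma_j)\neq0$ for $0\le j\le k$, and $\gamma_{j-1}\xrightarrow{j}\gamma_j$ for $1\le j\le k$.
Put $\gamma_j=\gamma_k$ for $j>k$.
We call $(\gamma_j)_{j\geq0}$ a {\it chain} for $Y$.

Let $m(\gamma)$ be the sum of the coefficients of $\alpha_r$ and $\beta_r$ in $\gamma$.
For a chain, we put
$$d_j=\deg\gamma_j,\qquad m_j=m(\gamma_j),\qquad
\psi_j=\begin{cases}2d_j-2&(j<r)\\2d_j-2-m_j&(j\geq r).\end{cases}$$

\begin{lemm}
\label{loss}
The sequence $m_j$ is non-decreasing, and $m_j=m_0$ for $j\le r$.
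We have
$$v(\Pi_k\cdot Y)\geq v(Y_0(\gamma_0))-2^{-r}m_0-\Psi,\quad\text{where}\quad\Psi=\sum_{j\geq1}2^{-j-1}\psi_j.$$
\end{lemm}
\begin{proof}
The first assertion follows from Lemma \ref{step} (i), because $u_{rj}=0$ for $j\le r$.
By the same lemma and \eqref{valuations},
$$v(Y_j(\gamma_j))\geq v(Y_{j-1}(\gamma_{j-1}))-2^{-j}\big(2(d_j-d_{j-1})-(m_j-m_{j-1})\big)\quad(1\le j\le k).$$
We add these inequalities and sum by parts.
As $d_0=1$, the total amount subtracted is
$$\sum_{j\geq1}2^{-j-1}\big(2(d_j-1)-(m_j-m_0)\big)=\Psi+m_0\sum_{j\geq r}2^{-j-1}=\Psi+2^{-r}m_0.\qedhere$$
\end{proof}

We will evaluate such sums using $\sum_{j\geq1}2^{-j-1}=\frac12$ and $\sum_{j\geq1}j2^{-j-1}=1$.

\begin{lemm}
\label{type I}
Let $Y=Y^{\mathrm I}$ and $\gamma_0=\gamma(i,i',l)$.
Then
$$v(Y_0(\gamma_0))\geq B-2+2^{-r}m_0.$$
If $r=2$ and $l=1$, then the right-hand side can be increased by $\frac12$.
\end{lemm}
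\begin{proof}
Put $\varphi(Z)=(Z^2+Z)(Z+z_1)^l$.
By Lemma \ref{frames} (iii), the coordinate of $Y_0$ at $\gamma_0$ is $p_i(\tz)p_{i'}(\tz)S$, where
$$S=\frac{\varphi(\tz)}{f(\tz)^2}+\frac{\varphi(z)}{f(z)^2}.$$
If $i\geq r$, then $p_i(\tz)$ contains the factor $\tz+z_r$, which has valuation $2^{-r}$.
Since $m_0$ counts the indices among $i,i'$ which are at least $r$, we get $v(p_i(\tz)p_{i'}(\tz))\geq2^{-r}m_0$.

We have $f(\tz)^2=f(z)^2(1+u^2)$ with $v(u^2)\geq2(B-1)\geq B+1$.
Therefore
$$S=\frac{\varphi(\tz)+\varphi(z)+u^2\varphi(z)}{f(\tz)^2},\qquad v(S)\geq B-2+\min\{v(\varphi'(z)),1\}.$$
This proves the first assertion.
If $l=1$, then $\varphi'(z)=z^2+z_1=(z_0+z_2)^2$.
For $r=2$ this has valuation $\frac12$ by \eqref{valuations}.
\end{proof}

\begin{lemm}
\label{type II}
Let $Y=Y^{\mathrm{II}}$ and $\gamma_0=\gamma(i,i',l)$.
\begin{enumerate}[(i)]
\item No $\gamma_j$ is a real root fixed by $\iota$. In particular, $i\neq i'$ and $d_j\le d_{j-1}+1$ for all $j\geq1$.
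\item We have $v(Y_0(\gamma_0))\geq B-2$. If $r=2$ and $m_0=2$, then the right-hand side can be increased by $\frac12$.
\end{enumerate}
\end{lemm}
\begin{proof}
By Lemma \ref{frames} (iii),
$$Y_0=\ep h(z)\big(\bp'(z)\otimes\bp(z)+\bp(z)\otimes\bp'(z)\big)\otimes(1,z+z_1).$$
This element lies in the image of $1+\iota$.
Since $\iota$ commutes with the action of each $c_j$, so does every $Y_j$.
In characteristic $2$, an element of this image has component zero at each real root fixed by $\iota$.
The roots $\gamma(i,i,l)$ and $n\delta+\xi$ are fixed, so (i) follows from Lemma \ref{step} (ii).

The first inequality in (ii) is clear from the formula for $Y_0$.
If $r=2$ and $m_0=2$, then $\{i,i'\}=\{2,3\}$.
Since $p_3=(Z+z_3)p_2$, we have $p_2'p_3+p_2p_3'=p_2^2$.
Finally, $v(p_2(z)^2)\geq2v(z+z_2)=\frac12$.
\end{proof}

\section{The case of the place of degree $3$}
\label{cubic}
In this section $r=3$ and $B=4$.

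\begin{prop}
\label{cubic prop}
For all $k\geq0$, we have $v(\Pi_k\cdot Y^{\mathrm I})\geq0$ and $v(\Pi_k\cdot Y^{\mathrm{II}})\geq0$.
\end{prop}
\begin{proof}
First consider a chain for $Y^{\mathrm I}$.
Put $n_j=\lfloor(d_j-1)/4\rfloor$.
If $d_j=d_{j-1}+2$, then $n_j=n_{j-1}+1$ by Lemma \ref{step} (ii).
So $d_j-n_j$ increases by at most one in each step, and
$$d_j-n_j\le j+1.$$
The root $\gamma_j-n_j\delta$ has positive degree, so its coefficients are non-negative.
Since $m(\delta)=2$, we obtain $m_j\geq2n_j$.
Hence $\psi_j\le2j$ for $j\geq3$.
The same holds for $j=1,2$, because $d_1\le2$ and $d_2\le3$.
Thus $\Psi\le2=B-2$, and we conclude by Lemma \ref{loss} and Lemma \ref{type I}.

Next consider a chain for $Y^{\mathrm{II}}$.
By Lemma \ref{type II} (i), $d_j\le j+1$.
So $\psi_j\le2j$ for $j<3$, and $\psi_j\le2j-m_0$ for $j\geq3$.
Thus $2^{-3}m_0+\Psi\le2=B-2$, and we conclude by Lemma \ref{loss} and Lemma \ref{type II} (ii).
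\end{proof}

\section{The case of the place of degree $2$}
\label{quadratic}
In this section $r=2$ and $B=\frac{13}{4}$.
We need one more property of the root system.

\begin{lemm}
\label{theta}
Every root $\gamma$ satisfies $\deg\gamma-m(\gamma)\le2$.
If equality holds, then $\gamma$ is a real root fixed by $\iota$.
\end{lemm}
\begin{proof}
Set $\theta=2\xi+\alpha_1+\beta_1+\eta$.
It has pairing $1$ with $\xi$, pairing $-1$ with $\alpha_2$ and $\beta_2$, and pairing $0$ with the other simple roots.
So $\deg\gamma-m(\gamma)=(\gamma,\theta)$.
In particular $(\theta,\theta)=2$, so $\theta$ is a real root.
Hence $(\gamma,\theta)\le2$, with equality only if $\gamma\in\theta+\Z\delta$.
\end{proof}

\begin{prop}
\label{quadratic prop}
For all $k\geq0$, we have $v(\Pi_k\cdot Y^{\mathrm I})\geq0$ and $v(\Pi_k\cdot Y^{\mathrm{II}})\geq0$.
\end{prop}
\begin{proof}
First consider a chain for $Y^{\mathrm I}$, with $\gamma_0=\gamma(i,i',l)$.
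By Lemma \ref{loss} and Lemma \ref{type I}, it suffices to show that $\Psi\le\frac74$ if $l=1$, and that $\Psi\le\frac54$ if $l=0$.
We have $\psi_j\le d_j$ for all $j\geq1$.
Indeed, this follows from $d_1\le2$ if $j=1$, and from Lemma \ref{theta} if $j\geq2$.

By Lemma \ref{step} (ii), we always have $d_1\le2$, $d_2\le3$ and $d_j\le2j-1$ for $j\geq2$.
So
$$\Psi\le\frac12+\sum_{j\geq2}(2j-1)2^{-j-1}=\frac74.$$
Suppose that $l=0$.
Then $(\gamma_0,\xi)\geq0$.
Since $c_1=x_\xi(h(z_1))$, we get $d_1=1$.
Hence $d_2\le2$ and $d_j\le2j-2$ for $j\geq2$.
So
$$\Psi\le\frac14+\sum_{j\geq2}(2j-2)2^{-j-1}=\frac54.$$

Next consider a chain for $Y^{\mathrm{II}}$.
By Lemma \ref{loss} and Lemma \ref{type II} (ii), it suffices to show that $\frac{m_0}{4}+\Psi$ is at most $\frac74$ if $m_0=2$, and at most $\frac54$ if $m_0\le1$.
By Lemma \ref{type II} (i) and Lemma \ref{theta}, we have
\begin{equation}
\label{short}
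d_j\le d_{j-1}+1\quad\text{and}\quad d_j-m_j\le1\qquad(j\geq1).
\end{equation}
In particular $\psi_1\le2$, and $\psi_j\le d_j-1$ for $j\geq2$.

Suppose that $m_0=2$.
Since $d_j\le j+1$, we get
$$\frac{m_0}{4}+\Psi\le\frac12+\frac12+\sum_{j\geq2}j2^{-j-1}=\frac74.$$
Suppose that $m_0\le1$.
Then $m_2=m_0\le1$ by Lemma \ref{loss}, and so $d_2\le2$ by \eqref{short}.
Hence $d_j\le j$ for $j\geq2$, and
$$\frac{m_0}{4}+\Psi\le\frac14+\frac12+\sum_{j\geq2}(j-1)2^{-j-1}=\frac54.$$
This proves the proposition, and with it Theorem \ref{genus theorem} and Theorem \ref{main thm}.
\end{proof}

\end{document}
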